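\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}

\title{Thin flow boxes and hyperbolic entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

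\begin{document}

\begin{abstract}
We prove that every Brody hyperbolic holomorphic foliation on a compact complex surface has finite hyperbolic entropy in the sense of Dinh, Nguy\^en and Sibony. The singularities are arbitrary, and the bound is an absolute constant. Finiteness was previously known for non-degenerate singularities. The proof covers large leafwise discs by thin flow boxes and labels nearby leaves by pairs of marked points. It rests on a gap phenomenon for leaves passing near a saddle-node.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The entropy of a regular foliation, introduced by Ghys, Langevin and Walczak in \cite{GLW}, measures how quickly its leaves separate. A holomorphic foliation on a compact complex surface usually has singular points; on the projective plane it always does. Dinh, Nguy\^en and Sibony proposed in \cite{DNS1} a notion suited to this setting. When the leaves are hyperbolic Riemann surfaces, each is parametrized by the Poincar\'e disc, and hyperbolic distance serves as time. The \emph{hyperbolic entropy} $h(\F)$ is the exponential growth rate, in $R$, of the number of distinguishable parametrized leafwise discs of radius $R$. We refer to \cite{Nguyen} for its place in the ergodic theory of foliations.

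The first question about this invariant is whether it is finite. For compact transversally smooth laminations without singularities, this was proved in \cite{DNS1}. Singularities make the question much harder. Even near a linear singular point, the holonomy along a path of Poincar\'e length $R$ may expand distances by a factor which is doubly exponential in $R$. The main theorem of \cite{DNS2} says that the entropy is nevertheless finite for a Brody hyperbolic foliation on a compact surface, provided that all singularities are linearizable. Bacher (\cite{Bacher}) extended this to non-degenerate singularities, that is, to those at which the linear part of a generating vector field is invertible.

Both proofs use a precise description of the flow and of the leafwise Poincar\'e metric near a non-degenerate singular point. To our knowledge, the case of degenerate singularities has remained open. It does not follow from the known case by blowing up, for two reasons. First, the exceptional divisor may contain parabolic leaves, so that Brody hyperbolicity is lost. Second, blowing up does not remove saddle-nodes, near which the expansion can be triply exponential in $R$.

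\subsection{The main results}

We settle the finiteness question on compact surfaces. Our main result, Theorem~\ref{thm:main}, provides an absolute constant $h_0$ such that
\[
h(\F)\leq h_0
\]
for every Brody hyperbolic holomorphic foliation $\F$ on every compact complex surface. Nothing is assumed about the singularities, and the surface need not be K\"ahler. We make no attempt to optimize $h_0$. The theorem has the following consequences.
\begin{itemize}
\item A foliation on a compact complex surface whose leaves are all hyperbolic has finite hyperbolic entropy if and only if it is Brody hyperbolic (Corollary~\ref{cor:iff}). Thus the one remaining hypothesis is necessary.
\item The entropy is finite whenever no entire curve is tangent to the foliation. In particular, it is finite for every foliation on a compact Kobayashi hyperbolic surface (Corollary~\ref{cor:entire}).
\end{itemize}

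\subsection{Ideas behind the main theorem: boxes and marked points}

Call a quantity moderate if it is at most exponential in $R$. We cover a leafwise disc of radius about $3R$, centered at a point $y$ of a transversal, by moderately many flow boxes. Their transverse widths are very uneven. There is a radius $\rho(y)$ such that any leaf starting within $\rho(y)$ of $y$ runs close to the core of every box. Such a leaf receives an almost holomorphic map from the disc, and the Schwarz lemma then allows us to compare the two uniformizations. This way of comparing uniformizations comes from \cite{DNS1,DNS2}. There the map is corrected by solving a Beltrami equation; for us a Cauchy transform suffices.

The radius $\rho(y)$ can be extremely small, and we do not estimate it. Instead, we mark moderately many points of the surface, so that every box contains two of them in a prescribed position. The box responsible for the value of $\rho(y)$ gives two points $y_1,y_2$ of the transversal with
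\[
2|y-y_1|\leq |y_1-y_2|<\rho(y).
\]
Only moderately many points of the transversal can arise as $y_1$ or $y_2$. Two points $y,y'$ which give the same pair are within $\min\{\rho(y),\rho(y')\}$ of one another, and so counting pairs bounds the entropy.

\subsection{Ideas behind the main theorem: saddle-nodes}

After reduction of singularities, the foliation looks regular in logarithmic coordinates, except at certain saddle-nodes. Consider the model $z^2\partial_z+w\partial_w$, and put $\Lambda=1/|z|$ and $\ell=\log(1/|w|)$. Where $\ell$ is small, it is natural to compare leaves at equal values of $w$. Where $\ell$ is comparable to $\Lambda$, it is natural to compare them at equal values of $z$. Our discs may reach points where $\Lambda$ is doubly exponential in $R$, and there the two comparisons are far from compatible.

We show that they never have to be reconciled: at a point which can be reached in time $3R+1$ from a fixed transversal, either $\ell$ or $\Lambda/\ell$ is moderate. In the intermediate region a leaf looks like a half-plane, along whose boundary it winds around the strong separatrix and picks up area. An area bound then forces the Poincar\'e metric of the leaf to dominate a fixed multiple of that of the half-plane, which makes the region expensive to enter.

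\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and recalls the classical results we use. In Section~\ref{sec:depth} we bound how close a leafwise disc comes to the singular set and how much area it has. The gap near saddle-nodes is established in Section~\ref{sec:gap}. Section~\ref{sec:boxes} constructs the boxes and the marked points, and Section~\ref{sec:shadow} uses the boxes to compare nearby leaves. The main theorem and its corollaries are proved in Section~\ref{sec:entropy}.

\section{Preliminaries}\label{sec:prelim}

We write $D(a,r)$ for the Euclidean disc in $\C$ with center $a$ and radius $r$. The unit disc $\D$ carries the Poincar\'e metric of curvature $-1$, and $\D_R=D(0,\tanh(R/2))$ is the disc of hyperbolic radius $R$ about $0$.

\subsection{Foliations and hyperbolic entropy}

Let $M$ be a compact complex surface with a Hermitian metric $\omega$ and associated distance $\dist$. A \emph{holomorphic foliation} $\F$ on $M$ is given by a holomorphic line bundle $T_\F$ and a holomorphic bundle map $X\colon T_\F\to TM$ whose zero set $E$ is finite. In a trivialization of $T_\F$, the map $X$ is a vector field. The \emph{leaves} are those of the regular foliation of $M\setminus E$.

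If the leaf through $x\in M\setminus E$ is hyperbolic, we let $\phi_x$ be a universal covering map from $\D$ onto it with $\phi_x(0)=x$. This map is unique up to a rotation of $\D$.

\begin{Def}[\cite{DNS1,DNS2}]
The foliation $\F$ is \emph{Brody hyperbolic} if $\|\phi'(0)\|$ is uniformly bounded over all holomorphic maps $\phi$ from $\D$ into leaves.

If all leaves are hyperbolic, set
\[
\dist_R(x,x')=\inf_{\theta\in\mathbb R}\ \sup_{\xi\in\D_R}
\dist\big(\phi_x(\xi),\phi_{x'}(e^{i\theta}\xi)\big),
\]
and let $N(R,\eps)$ be the least number of $\dist_R$-balls of radius $\eps$ which cover $M\setminus E$. The \emph{hyperbolic entropy} of $\F$ is
\[
h(\F)=\sup_{\eps>0}\ \limsup_{R\to\infty}\frac1R\log N(R,\eps).
\]
\end{Def}

The leaves of a Brody hyperbolic foliation are hyperbolic, and the maps $\phi_x$ are uniformly Lipschitz from the Poincar\'e disc to $(M,\omega)$.

\subsection{Univalent maps}

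We refer to the following facts as \emph{Koebe's theorems}; see \cite[Chapter~1]{Pommerenke}. If $G$ is univalent on $\D$ and $r=|G'(0)|$, then
\[
\frac{r|a|}{(1+|a|)^2}\leq |G(a)-G(0)|\leq\frac{r|a|}{(1-|a|)^2},
\]
and $G(D(0,s))\supseteq D(G(0),sr/4)$ for $s\leq1$. Moreover, for $|a|\leq 3/4$, the quantity $|\log(G'(a)/G'(0))|$ is at most an absolute multiple of $|a|$.

\subsection{Reduction of singularities}

A singular point is \emph{reduced} if the linear part of a generating vector field has eigenvalues $\alpha\neq0$ and $\beta$, with $\beta/\alpha$ not a positive rational number. It is a \emph{saddle-node} if $\beta=0$. A saddle-node has exactly one smooth invariant curve tangent to the $\alpha$-eigenspace, its \emph{strong separatrix}. We use Seidenberg's theorem in its usual strengthened form, and Dulac's normal form.

\begin{Thm}[{\cite{Seidenberg}; see \cite[Chapter~1]{Brunella}, \cite[\S8]{IY}, \cite{MR}}]\label{thm:reduction}
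\
\begin{enumerate}
\item There is a composition of point blow-ups $\pi\colon\tM\to M$ over $E$ such that $Y=\pi^{-1}(E)$ is a simple normal crossing divisor and the lifted foliation $\tF$ has only reduced singularities. One can arrange that the non-invariant components of $Y$ are pairwise disjoint, contain no singular point of $\tF$, and are everywhere transverse to $\tF$.
\item Near a saddle-node there are coordinates in which the strong separatrix is $\{z=0\}$ and the foliation is generated by
\begin{equation}\label{eq:dulac}
z^{p+1}\partial_z+\big(w+z\,k(z,w)\big)\partial_w,
\end{equation}
with $p\geq1$ and $k$ holomorphic.
\end{enumerate}
\end{Thm}

We identify $M\setminus E$ with $\tM\setminus Y$. Leaves and their Poincar\'e metrics always refer to $\F$ on this open set. A \emph{bad point} is a saddle-node of $\tF$ near which $Y$ coincides with the strong separatrix.

Recall that the bundle of logarithmic vector fields has local frame $(z\partial_z,\partial_w)$ where $Y=\{z=0\}$, and $(z\partial_z,w\partial_w)$ where $Y=\{zw=0\}$. Its sections are the vector fields tangent to $Y$.

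\begin{Lemma}\label{lem:log}
Near any point $q\in\tM$ which is not bad, $\F$ is generated off $Y$ by a nowhere vanishing section of the bundle of logarithmic vector fields.
\end{Lemma}

\begin{proof}
Let $V$ be a local generator of $\tF$. If $q$ lies on a non-invariant component $\{z=0\}$, take $zV$. Otherwise $V$ is logarithmic, and it will do if $V(q)\neq0$. So let $q$ be singular. For a component $\{z=0\}$ of $Y$ through $q$, the coefficient of $z\partial_z$ in $V$, evaluated at $q$, is the eigenvalue transverse to that component. If there are two components, these coefficients are the two eigenvalues, and one is nonzero. If there is one component and the coefficient vanishes, then $q$ is bad.
\end{proof}

For each component $Y_j$ of $Y$, choose a Hermitian metric on $\mathcal O(Y_j)$ and a defining section $\sigma_j$ such that $\lambda_j=-\log\|\sigma_j\|^2\geq1$. By induction on the number of blow-ups, there is a smooth function $\psi$ on $\tM\setminus Y$, bounded in modulus by a multiple of $\sum_j\lambda_j$, such that $\pi^*\omega+i\partial\dbar\psi$ extends to a Hermitian metric $\widetilde\omega$ on $\tM$. Indeed, at each step one adds a small multiple of $\log\|\sigma\|^2$, where $\sigma$ defines the new exceptional curve and the metric has negative curvature along that curve. The \emph{logarithmic metric} on $M\setminus E$ is
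\[
g=\widetilde\omega+\sum_j i\,\partial\lambda_j\wedge\dbar\lambda_j .
\]
Near a point of $Y$ it is comparable to the Euclidean metric in the \emph{logarithmic coordinates} $(\log z,w)$ or $(\log z,\log w)$. It dominates a multiple of $\omega$.

\subsection{Conventions}

\begin{Notation}\label{notation}
From here until the end of the proof of Proposition~\ref{prop:transversal}, we fix a Brody hyperbolic foliation $\F$ and a foliated chart $D(0,3)^2\subseteq M\setminus E$ with horizontal plaques. We set
\[
\Sigma=\{0\}\times\overline{D(0,2)},\qquad \Sigma_0=\{0\}\times\overline{\D},
\]
and regard these as subsets of $\C$.

The number $R$ is a large parameter, and $T=e^R$. \emph{All assertions are made for sufficiently large $R$}, with a threshold which may depend on all the fixed data, but not on the points under consideration. The letters $c$ and $C$, and the constants in $O(\cdot)$, are positive and depend only on the fixed data.

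A quantity is \emph{moderate} if it is at most $T^n$ for an \emph{absolute} constant $n$. In particular, every constant $C$ is moderate. The letter $K$ denotes a number of the form $T^n$ with $n$ absolute, and may change from one occurrence to the next. The moderate numbers $K_0,\dots,K_4$ are fixed once chosen.

A point is \emph{accessible} if it equals $\phi_y(\xi)$ for some $y\in\Sigma_0$ and $\xi\in\overline{\D}_{3R+1}$.
\end{Notation}

\section{Depth and area of leafwise discs}\label{sec:depth}

In this section we prove two estimates which require no information about the type of the singularities.

\begin{Lemma}\label{lem:depth}
For $y\in\Sigma_0$ and $\xi\in\D_{5R}$ we have $\dist(\phi_y(\xi),E)\geq e^{-K}$. Consequently, $\lambda_j\circ\phi_y\leq K$ on $\D_{5R}$ for all $j$.
\end{Lemma}

\begin{proof}
Put $\phi=\phi_y$ and fix a Hermitian metric on $T_\F$. Write $d\phi=X\circ\tau$, where $\tau$ is a nowhere vanishing holomorphic section of $T^*\D\otimes\phi^*T_\F$. Using the Poincar\'e metric on $\D$, set
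\[
v=\log\|\tau\|,\qquad \beta=\log\|X\circ\phi\|.
\]
Since $\phi$ is uniformly Lipschitz, the bundles involved have uniformly bounded curvature. Hence $|\Delta v|\leq C$ and $\Delta\beta\geq-C$, where $\Delta$ is the hyperbolic Laplacian. We also have $\beta\leq C$, $\beta(0)\geq-C$ and $v(0)\leq C$.

By compactness of $M$, the flows of finitely many local vector fields representing $X$ are defined for complex times of modulus less than $c$, with one of them available at every point. They carry regular points along leaves. The Schwarz lemma, applied to lifts of these flows, gives $v\geq-C$. We apply Harnack's inequality, for nonnegative functions with bounded Laplacian, along a chain of unit hyperbolic discs. The multiplicative constant in each step is absolute, so $v\leq K$ on $\D_{5R+1}$.

Along the flow of a vector field $X$ we have $\frac{d}{dt}X=DX\cdot X$. Thus $\log\|X\|$ is uniformly Lipschitz in the flow time, and so $\|d\beta\|\leq Ce^v\leq e^K$ on $\D_{5R+1}$. It therefore suffices to show that $\beta\geq-K'$ at some point within hyperbolic distance $e^{-K}$ of $\xi$, with $K'$ moderate.

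Choose a coordinate $\zeta$ on the Poincar\'e disc centered at $\xi$. The function $\beta-C\log(1-|\zeta|^2)$ is subharmonic, so its maximum $m(s)$ on $\{|\zeta|\leq e^s\}$ is convex in $s$. Let $s_1<s_2$ correspond to the hyperbolic radii $5R$ and $5R+1$. Then $m(s_1)\geq-C$, because the smaller disc contains the original origin. Also $m(s_2)\leq CR$ and $s_2-s_1\geq cT^{-5}$. Convexity gives $m(s)\geq -C-K|s|$ for $s\leq s_1$, which is what we need.

We have shown that $\beta(\xi)\geq-K$. The first assertion follows because $\|X\|\leq C\dist(\cdot,E)$, and the second because $\pi$ is Lipschitz.
\end{proof}

\begin{Lemma}\label{lem:area}
For $y\in\Sigma_0$ we have $\int_{\D_{4R}}\phi_y^*g\leq K$.
\end{Lemma}

\begin{proof}
Put $\phi=\phi_y$. Take a cutoff $\chi$ which equals $1$ on $\D_{4R+1}$, is supported in $\D_{4R+2}$, and satisfies $|\Delta\chi|\leq C$. By Brody hyperbolicity and Lemma~\ref{lem:depth},
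\[
\int\chi\,\phi^*\widetilde\omega
=\int\chi\,\phi^*\omega+\int(\psi\circ\phi)\,i\partial\dbar\chi\leq K.
\]
The form $i\partial\dbar\lambda_j$ extends smoothly to $\tM$, so
\[
2i\,\partial\lambda_j\wedge\dbar\lambda_j
=i\partial\dbar(\lambda_j^2)-2\lambda_j\,i\partial\dbar\lambda_j
\leq i\partial\dbar(\lambda_j^2)+C\lambda_j\widetilde\omega .
\]
Integrate the pullback of this inequality against a similar cutoff, equal to $1$ on $\D_{4R}$ and supported in $\D_{4R+1}$. The preceding estimate and Lemma~\ref{lem:depth} bound the result by $K$.
\end{proof}

\section{A gap near saddle-nodes}\label{sec:gap}

Throughout this section we work near a bad point, in the coordinates of \eqref{eq:dulac}. After rescaling $w$, the chart contains the set where $|w|\leq1$ and $|z|$ is small. We shrink the range of $z$, independently of $R$, whenever convenient. For $z\neq0$, put
\[
\Lambda(z)=\frac1{p|z|^p}.
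\]

\subsection{Approximate center manifolds}

Fix $z_0\neq0$ and write $\Lambda=\Lambda(z_0)$. In terms of the flow time $t$, the first coordinate is
\[
z(t)=z_0(1-pz_0^pt)^{-1/p},\qquad |t|\leq\Lambda/2 .
\]
This map is injective, so we may use $t$ as a coordinate in place of $z$. We have $|z(t)|\leq2|z_0|$ and $|\Lambda(z(t))-\Lambda|\leq|t|$. The leaves are the graphs of solutions of $dw/dt=w+z\,k(z,w)$. Two distinct solutions with values in $\overline\D$ satisfy
\begin{equation}\label{eq:difference}
\Big|\frac{d}{dt}\log(w_1-w_2)-1\Big|\leq\frac1{10}.
\end{equation}
In particular, $|w_1-w_2|$ changes by a factor of at most $e^{2s}$ along a time segment of length $s$.

The next lemma is an elementary local substitute for the classical sectorial center manifolds (cf.\ \cite{MR}).

\begin{Lemma}\label{lem:center}
For each small $z_0\neq0$ there is a solution $m_{z_0}$ on $\{|t|<\Lambda/4\}$ with $|m_{z_0}|\leq C|z_0|$. If we put $\mu(z_0)=m_{z_0}(0)$, then
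\begin{equation}\label{eq:center}
|m_{z_0}(t)-\mu(z(t))|\leq e^{-\Lambda/10}\qquad\text{for }|t|\leq\Lambda/20 .
\end{equation}
\end{Lemma}

\begin{proof}
Take the solution which vanishes at $t=\Lambda/2$, and continue it along the segments from $\Lambda/2$ to points of $D(0,\Lambda/4)$. These make an angle at most $\pi/6$ with the negative real direction. Along them the derivative of $|w|$ with respect to arc length is at most $-|w|/2+C|z_0|$. So the solution exists and is $O(|z_0|)$ on their union.

If $|t|\leq\Lambda/20$, the solutions attached to $z_0$ and to $z(t)$ are both defined on the time segment $[t,t+\Lambda/6]$. Their difference is at most $1$ at its right endpoint. By \eqref{eq:difference}, it is at most $e^{-0.9\Lambda/6}$ at $t$.
\end{proof}

For a point $x=(z,w)$ of the chart with $z\neq0$, we define
\[
\Lambda(x)=\Lambda(z),\qquad \ell(x)=-\log|w-\mu(z)|,
\]
where $\ell(x)=\infty$ is allowed.

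Suppose that $x=(z_0,w_0)$ satisfies $4\leq\ell(x)<\infty$. Near $x$ we use the coordinates
\begin{equation}\label{eq:tu}
(t,u),\qquad u=\log\big(w-m_{z_0}(t)\big),
\end{equation}
in which $x=(0,u_0)$ and $\re u_0=-\ell(x)$. By \eqref{eq:difference}, we have $|dt/du-1|\leq1/9$ along leaves, as long as $|t|<\Lambda/4$ and $\re u<-1$. Hence part of the leaf through $x$ is parametrized by the convex domain
\[
H=\{u:\ \re u<-1,\ |u-u_0|<\Lambda/10\},
\]
with $|t(u)|\leq2|u-u_0|$. The parametrization is injective, because $\re(dt/du)>0$.

\subsection{The Poincar\'e metric and the gap}

\begin{Lemma}\label{lem:wall}
There are a moderate $K_0\geq T$ and an absolute constant $\eps_0>0$ with the following property. Let $x=\phi_y(\xi)$ lie in the chart, with $y\in\Sigma_0$ and $\xi\in\overline\D_{3R+1}$. Suppose that $\ell=\ell(x)$ and $\Lambda=\Lambda(x)$ satisfy
\[
4\leq\ell\leq\Lambda/100,\qquad \Lambda\geq100K_0 .
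\]
Let $G\colon H\to\D$ be the lift under $\phi_y$ of the parametrization above with $G(u_0)=\xi$. Then
\[
\frac{|G'(u_0)|}{1-|\xi|}\geq
\begin{cases}
1/K&\text{if }\ell\leq K_0,\\
\eps_0/\ell&\text{if }\ell\geq K_0.
\end{cases}
\]
\end{Lemma}

\begin{proof}
The map $G$ is univalent. Consider the set
\[
J=\Big\{u:\ \re u=-2,\ |u-u_0|\leq\frac{\Lambda}{20},\
|G(u)-\xi|\leq\frac{1-|\xi|}2\Big\}.
\]
For $u\in J$ we have $D(u,1)\subseteq H$, so the Schwarz lemma gives $G(D(u,1/2))\subseteq\D_{4R}$. On these discs $w=m_{z_0}(t(u))+e^u$ satisfies $|dw/du|\geq c$, since $m_{z_0}'=O(|z_0|)$. Their union has area at least the length of $J$. By Lemma~\ref{lem:area}, this length is therefore moderate. Choose $K_0\geq T$ so that it is always less than $K_0/10$.

Suppose that $\ell\leq K_0$. The segment $\{\re u=-2,\ |\im(u-u_0)|\leq K_0\}$ contains a point $u\notin J$. We can join $u_0$ to $u$ by moving horizontally to the line $\re u=-K_0$, then vertically, and then horizontally again. This shows that their hyperbolic distance in $H$ is at most an absolute multiple of $\log K_0$. The conformal radius of $H$ at $u_0$ is at most $4\ell$. Koebe's theorems now give
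\[
\tfrac12(1-|\xi|)<|G(u)-\xi|\leq K|G'(u_0)|.
\]

Suppose that $\ell\geq K_0$. Let $Q$ be the square with center $u_0$ and half-side $d=\ell-2$ whose right side lies on $\re u=-2$. Its closure lies in $H\cap D(u_0,\Lambda/20)$. Let $F\colon\D\to Q$ be a conformal map with $F(0)=u_0$, and put
\[
f=\frac{G\circ F-\xi}{(G\circ F)'(0)}.
\]
By Koebe's theorems, $\log(4|f(s)/s|)$ is a nonnegative harmonic function on $\D$. It is continuous up to the boundary, and its mean is $\log4$. On the middle half of the right side of $Q$, which has length $d$, harmonic measure from $u_0$ is comparable to length divided by $d$, with absolute constants. Markov's inequality thus yields an absolute constant $C_0$ and a subset of that side, of length at least $d/2$, on which
\[
|G(u)-\xi|\leq C_0\,d\,|G'(u_0)|.
\]
Since $d/2\geq K_0/10$, this subset is not contained in $J$. Therefore $C_0d\,|G'(u_0)|>(1-|\xi|)/2$, and we may take $\eps_0=1/(2C_0)$.
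\end{proof}

\begin{Prop}\label{prop:gap}
There is a moderate $K_1\geq100K_0$ such that no accessible point $x$ in the chart satisfies
\[
K_1\leq\ell(x)\leq\Lambda(x)/K_1 .
\]
\end{Prop}

\begin{proof}
Let $x=\phi_y(\xi)$, with $y\in\Sigma_0$ and $\xi\in\overline\D_{3R+1}$, and suppose that
\begin{equation}\label{eq:zone}
K_0\leq\ell(x)\leq\Lambda(x)/100 .
\end{equation}
Write $\ell=\ell(x)$ and $\Lambda=\Lambda(x)$. By Lemma~\ref{lem:wall} and Koebe's theorems, $G(D(u_0,\ell/4))$ contains the closed hyperbolic disc about $\xi$ of some absolute radius $\eps_1>0$. For $u\in D(u_0,\ell/4)$ we have $|t(u)|\leq\ell/2$. By \eqref{eq:center}, the corresponding value of $|w-\mu(z)|$ differs from $e^{\re u}$ by at most $e^{-\Lambda/10}\leq e^{-10\ell}$. Thus on that hyperbolic disc, both $\ell\circ\phi_y$ and $\Lambda\circ\phi_y$ stay within a factor $2$ of their values at $\xi$.

Let $n_1=\lceil(3R+1)/\eps_1\rceil$ and $K_1=100\cdot4^{n_1}K_0$, which is moderate. Suppose that $K_1\leq\ell\leq\Lambda/K_1$. Move from $\xi$ to $0$ along the radius, in $n_1$ steps of length at most $\eps_1$. Each step divides $\ell$ by at most $2$ and $\Lambda/\ell$ by at most $4$. By induction, \eqref{eq:zone} holds after every step. Hence $y$ lies in the chart and $\Lambda(y)\geq100T$. This is impossible for large $R$, since $\Sigma_0$ is a compact subset of $M\setminus E$.
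\end{proof}

We take the same $K_0$ and $K_1$ for all bad points.

\section{Boxes and marked points}\label{sec:boxes}

This section packages what we know about the singularities into four conditions, which are used in place of the local models from then on.

\begin{Def}
A \emph{box} centered at $x$ is an injective holomorphic map $\Theta\colon\D^2\to M\setminus E$, with $\Theta(0,0)=x$, which sends each disc $\D\times\{b\}$ into a leaf. We write $(a,b)$ for the coordinates on $\D^2$, and call $\Theta(\cdot,0)$ the \emph{central plaque}.
\end{Def}

\begin{Prop}\label{prop:boxes}
There are a moderate $K_3$ and, for each accessible $x$, a box $\Theta_x$ centered at $x$, such that the following conditions hold.
\begin{itemize}
\item[\textup{(Li)}] Each $\Theta_x$ is $C$-Lipschitz on $D(0,3/4)^2$ with respect to $g$.
\item[\textup{(Ov)}] Suppose that $\Theta_x(a_0,0)=\Theta_{x'}(a_0',0)$ with $|a_0|,|a_0'|\leq1/2$. Then the lengths of $\partial_a\Theta_x(a_0,0)$ and $\partial_a\Theta_{x'}(a_0',0)$ differ by a factor of at most $K_3$. Furthermore, possibly after interchanging the two boxes,
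\[
\Theta_x\big(D(a_0,1/K_3)\times D(0,1/K_3)\big)\subseteq\Theta_{x'}(\D^2).
\]
When this inclusion holds, we say that $\Theta_x$ \emph{fits into} $\Theta_{x'}$ at the common point.
\item[\textup{(Ar)}] Let $x=\phi_y(\xi)$, with $y\in\Sigma_0$ and $\xi\in\overline\D_{3R+1}$. Let $G\colon\D\to\D$ be the lift of the central plaque with $G(0)=\xi$. Then either $|G'(0)|\geq1/K_3$, or $\|\partial_a\Theta_x(a,0)\|_g\geq1/K_3$ for all $a\in\D$.
\item[\textup{(Ma)}] Let $\eta=T^{-n}$, with $n\geq1$ absolute. There is a set $\mathcal P\subseteq M\setminus E$ of moderate cardinality such that, for each accessible $x$, it contains points $\Theta_x(a_1,b_1)$ and $\Theta_x(a_2,b_2)$ with
\[
|a_1|,|a_2|\leq1/2,\qquad 4|b_1|\leq|b_2|\leq\eta/2 .
\]
\end{itemize}
\end{Prop}

The labels abbreviate ``Lipschitz'', ``overlap'', ``area'' and ``marked points''. Note that (Ov) does not require the widths of the two boxes to be comparable.

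\begin{proof}
Put $K_2=100TK_1^2$. Let $U$ be the union, over the bad points, of the sets $\{\Lambda>K_2,\ |w|<e^{-5}\}$. On $U$ we have $\ell\geq4$. By Proposition~\ref{prop:gap}, an accessible point $x$ is of exactly one of the following types:
\[
\text{I: }x\notin U;\qquad
\text{II: }x\in U,\ \ell(x)<K_1;\qquad
\text{III: }x\in U,\ \ell(x)>\Lambda(x)/K_1 .
\]
We first define the boxes, and then verify the conditions.

\smallskip
\noindent\emph{Step (1). Boxes of type I.}
Logarithmic coordinates identify a neighborhood of $x$ with a Euclidean ball of radius $c$ about $x$. There $\F$ is generated by a holomorphic vector field $V$ with $|V|\leq C$ and $|V(x)|\geq c/K_2$. Away from the bad points this follows from Lemma~\ref{lem:log} and compactness. Near a bad point it follows from \eqref{eq:dulac}, since either $|z|^p\geq c/K_2$ or $|w|\geq e^{-5}$.

Put $\kappa=1/(TK_2)$ and $V_0=V/|V(x)|$, and let $\mathbf e$ be a unit vector orthogonal to $V(x)$. Define
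\[
\Theta_x(a,b)=\exp(\kappa aV_0)(x+\kappa b\,\mathbf e).
\]
The first derivatives of $V_0$ are $O(K_2)$. So, after rescaling by $\kappa^{-1}$, the map $\Theta_x$ is $O(1/T)$-close to an isometry in the $C^1$ sense. In particular, it is a box, and it multiplies lengths by a factor between $c\kappa$ and $C\kappa$. Its image contains the $g$-ball of radius $c\kappa$ about $\Theta_x(a,0)$ whenever $|a|\leq1/2$.

\smallskip
\noindent\emph{Step (2). Boxes of type II.}
Write $\Lambda=\Lambda(x)$ and use the coordinates \eqref{eq:tu}. Let $\Theta_x(a,b)$ be the point with $u=u_0+a/100$ on the local leaf through $(t,u)=(b\Lambda/100,u_0)$. Its first coordinate satisfies
\begin{equation}\label{eq:typeII}
|t-b\Lambda/100|\leq|a|/50 .
\end{equation}
This is a box, and its image contains
\begin{equation}\label{eq:IIimage}
\{|t|<\Lambda/200,\ |u-u_0|<1/100\}.
\end{equation}
By \eqref{eq:center}, we have $\ell\leq K_1+1$ on this box.

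\smallskip
\noindent\emph{Step (3). Boxes of type III.}
Write $x=(z_0,w_0)$ and $L=\Lambda(x)/K_1$, so that $L>100TK_1$. Let $\Theta_x(a,b)$ be the image of $(z_0,w_0+be^{-L/4})$ under the flow of \eqref{eq:dulac} for time $aL/100$. By \eqref{eq:difference}, these solutions stay within $2e^{-L/4+L/50}$ of $m_{z_0}$. Thus $\Theta_x$ is well defined, and it is a box. On its central plaque, \eqref{eq:difference} and \eqref{eq:center} give
\begin{equation}\label{eq:typeIII}
|w-\mu(z)|\leq e^{-L+L/50}+e^{-\Lambda(x)/10}\leq e^{-0.9L}.
\end{equation}

\smallskip
\noindent\emph{Step (4). Conditions \textup{(Li)} and \textup{(Ar)}.}
For type I, both follow from Step~(1). For types II and III, the functions $\log(z/z_0)$ and $w$ are uniformly bounded on the box, so Cauchy's estimates give (Li). For type II, Lemma~\ref{lem:wall} gives $|G'(0)|\geq1/K$, as $\ell<K_1$ and $1-|\xi|\geq cT^{-3}$. For type III, we have
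\[
\|\partial_a\Theta_x\|_g\geq c\,|\partial_a\log z|=c\,|z|^pL/100\geq c/K_1 .
\]

\smallskip
\noindent\emph{Step (5). Condition \textup{(Ov)}.}
Let $q$ be the common point. Steps~(2) and~(3) show that central plaques of types II and III never meet, because $0.9L>K_1+1$.

Suppose that $x'$ has type I. Then $\Theta_x$ fits into $\Theta_{x'}$, by (Li) and Step~(1). If $x$ has type I or III, both lengths in (Ov) lie between $1/K$ and $C$. The same holds if $x$ has type II. Indeed, $q$ is within $g$-distance $C\kappa$ of $x'\notin U$, so the field \eqref{eq:dulac} has length at least $c/K_2$ at $q$, and $\partial_a\Theta_x$ is comparable to this field.

Suppose that both points have type II. Then both vectors in (Ov) are comparable to the field \eqref{eq:dulac}. Let $(t',u')$ be the coordinates attached to $x'$. By \eqref{eq:typeII}, the differences $t'-t$ and $\Lambda(x')-\Lambda(x)$ have modulus at most $1$. On the box $\Theta_x$ we have $|e^u|\geq e^{-K_1-1}$, whereas the two center solutions differ by at most $Ce^{-\Lambda(x)/10}$, by \eqref{eq:center}. Hence $u'=u+O(e^{-T})$ for suitable branches. It follows that $\Theta_x(D(a_0,1/4)\times D(0,1/4))$ lies in the set \eqref{eq:IIimage} attached to $x'$.

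Suppose that both points have type III. The lengths in (Ov) lie between $1/K$ and $C$, and the two values of $L$ differ by a factor of at most $2$. For each box, the $w$-coordinate over $z(q)$ is a univalent function of $b\in\D$. Order the boxes so that the derivative of this function at $b=0$ is no larger in modulus for $x$ than for $x'$. By Koebe's theorems, every solution with parameter $|b|<1/10$ in $\Theta_x$ is one of the solutions making up $\Theta_{x'}$. The times with $|a-a_0|<1/10$ also lie in the time range of $\Theta_{x'}$. Thus $\Theta_x$ fits into $\Theta_{x'}$.

We now fix $K_3$ large enough for Steps~(4) and~(5).

\smallskip
\noindent\emph{Step (6). Condition \textup{(Ma)}.}
Put $\delta=\eta/(TK_1)$. By Lemma~\ref{lem:depth}, all the boxes lie in a region where every $\lambda_j$ is at most $K$. Let $\mathcal P$ consist of the following points.
\begin{itemize}
\item A $\delta\kappa$-net of this region for the metric $g$.
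\item For each bad point, the points
\[
\big(z,\mu(z)+e^u\big),\qquad \big(z,\mu(z)\big),\qquad
\big(z,\mu(z)+e^{-\Lambda(z)/(2K_1)}\big).
\]
Here $z$ runs over a $\delta$-net, for the metric $|dz/z|$, of $\{|z|\geq e^{-K},\ \Lambda(z)\geq K_2/2\}$, and $u$ runs over a $\delta$-net of $\{-2K_1\leq\re u\leq-2,\ |\im u|\leq\pi\}$.
\end{itemize}
The logarithmic coordinates have moderate range, so these nets can be chosen with moderate cardinality.

Let $x$ have type I or II. Then $\mathcal P$ contains points whose box coordinates are within $O(\delta)$ of $(0,0)$ and of $(0,\eta/4)$. For type I, this follows from Step~(1). For type II, a change of $O(\delta)$ in $\log z$ changes $t/\Lambda(x)$ by $O(\delta)$. Replacing the center solution by $\mu$ changes $u$ by $O(e^{-T})$, and the assertion follows from \eqref{eq:typeII}. These two points satisfy (Ma).

Let $x$ have type III. Choose a net point $z(t_1)$ with $|t_1|\leq L/200$, and consider the marked points of the last two kinds over it. By \eqref{eq:typeIII}, their $w$-distances from the central plaque are, respectively, at most $e^{-0.9L}$ and between $e^{-0.52L}$ and $e^{-0.48L}$. Flowing back to time $0$ changes these distances by a factor of at most $e^{0.01L}$. Hence both points lie in the box, with $|a_1|=|a_2|\leq1/2$ and
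\[
|b_1|\leq e^{-0.64L},\qquad e^{-0.28L}\leq|b_2|\leq e^{-0.22L}.
\]
Since $L>100T$, condition (Ma) follows.
\end{proof}

\section{Shadowing a leaf}\label{sec:shadow}

Throughout this section we fix $y\in\Sigma_0$, and we put $\eta=T^{-n}$ with $n$ a sufficiently large absolute constant. None of the quantities $K$ in this section depends on $n$. We may therefore assume that each of the finitely many products $K\eta$ which occur is as small as required.

For $\xi\in\overline\D_{3R+1}$, let $G_\xi\colon\D\to\D$ be the lift under $\phi_y$ of the central plaque of $\Theta_{\phi_y(\xi)}$, with $G_\xi(0)=\xi$. This map is univalent. Put $r_\xi=|G_\xi'(0)|$, so that $r_\xi\leq1-|\xi|^2$.

\begin{Lemma}\label{lem:cover}
There are points $\xi_0=0,\xi_1,\dots,\xi_N\in\overline\D_{3R+1}$, with $N\leq K$, and radii $\tanh(3R/2)\leq s<s'<1$, with $s'-s\geq1/K$, such that the following holds for $r_i=r_{\xi_i}$. Each disc $D(\xi_i,r_i/32)$ meets $\overline{D(0,s)}$, and the discs $D(\xi_i,r_i/16)$ cover $\Omega=D(0,s')$.
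\end{Lemma}

\begin{proof}
By compactness and Vitali's covering lemma, there are finitely many disjoint discs $D(\xi_i,r_i/100)$ such that the discs $D(\xi_i,r_i/32)$ cover $\overline\D_{3R+1}$. Each of the disjoint discs lies in $\D_{4R}$ and contains $G_{\xi_i}(D(0,1/200))$. By (Ar), either its Euclidean area or its $\phi_y^*g$-area is at least $1/K$. Lemma~\ref{lem:area} shows that their number $N$ is moderate. Add the point $\xi_0=0$.

The interval $I=[\tanh(3R/2),\tanh((3R+1)/2)]$ has length $|I|\geq cT^{-3}$. Choose $s\in I$ so that the circle $\{|\xi|=s\}$ misses every disc $D(\xi_i,r_i/32)$ with $r_i\leq|I|/(N+1)$. Discard the discs which miss $\overline{D(0,s)}$. Every point of the circle lies in a remaining disc with $r_i\geq1/K$. After doubling the radii, the discs therefore cover $D(0,s')$ for some $s'\geq s+1/K$.
\end{proof}

We abbreviate $G_i=G_{\xi_i}$ and $\Theta_i=\Theta_{\phi_y(\xi_i)}$, and set
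\[
P_i=D(\xi_i,r_i/8)\subseteq G_i(D(0,1/2)),\qquad
Q_i=D(\xi_i,r_i/4)\subseteq G_i(\D).
\]
Call $i$ and $j$ \emph{adjacent} if $P_i\cap P_j\neq\varnothing$. The resulting graph is connected. By (Ov) and Koebe's theorems, adjacent indices satisfy $1/K\leq r_i/r_j\leq K$.

\begin{Lemma}\label{lem:transition}
Let $G_i(a_0)=G_j(a_0')\in P_i\cap P_j$, and suppose that $\Theta_i$ fits into $\Theta_j$ at the corresponding point. On $D(a_0,1/K_3)\times D(0,1/K_3)$ we then have
\[
\Theta_j^{-1}\circ\Theta_i(a,b)=(A(a,b),B(b)),
\]
where $B(0)=0$, $G_j(A(a,0))=G_i(a)$ and $|A(a,b)-A(a,0)|\leq2K_3|b|$. Moreover, $B$ is univalent on $D(0,1/K)$.
\end{Lemma}

\begin{proof}
The transition map preserves the horizontal foliation, so it has the stated form. The maps $G_j\circ A(\cdot,0)$ and $G_i$ are lifts of the same map and agree at $a_0$, so they coincide. The estimate for $A$ follows from the Schwarz lemma.

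We have $|A|\leq1$, and $|\partial_aA(a_0,0)|\geq1/K_3$ by (Ov). By Cauchy's estimates, there is a circle about $a_0$ on which $|A(a,0)-a_0'|\geq1/K$. Rouch\'e's theorem then gives, for every $|b|<1/K$, a point $a(b)$ with $A(a(b),b)=a_0'$. If $B(b)=B(b')$, the transition map takes the same value at $(a(b),b)$ and at $(a(b'),b')$. It is injective, so $b=b'$.
\end{proof}

Holonomy along the image of a path from $0$ to $\xi_i$ defines a germ of biholomorphism $h_i\colon(\Sigma,y)\to(\C,0)$, with values in the $b$-coordinate of $\Theta_i$. It is independent of the path, since $\D$ is simply connected. In the setting of Lemma~\ref{lem:transition} we have $h_j=B\circ h_i$. Define
\begin{equation}\label{eq:rho}
\rho(y)=\frac{\eta}{\max_i|h_i'(y)|}.
\end{equation}
The next proof is a version of the classical Denjoy--Schwartz distortion argument.

\begin{Lemma}\label{lem:holonomy}
Each $h_i$ extends holomorphically to $D(y,\rho(y))\subseteq\Sigma$, where it satisfies
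\begin{equation}\label{eq:linear}
|h_i(y')-h_i'(y)(y'-y)|\leq\tfrac19\,|h_i'(y)|\,|y'-y|.
\end{equation}
In particular $|h_i|\leq2\eta$, and the identities $h_j=B\circ h_i$ hold on this disc. Furthermore, each $y'$ in the disc equals $\Theta_0(a,h_0(y'))$ for some $a=O(\eta)$.
\end{Lemma}

\begin{proof}
We show, by induction on the distance $d$ from $0$ to $i$ in the adjacency graph, that $h_i$ extends and satisfies
\[
\big|\log\big(h_i'/h_i'(y)\big)\big|\leq(d+1)K\eta,
\]
with one $K$ for all $d$. As $d\leq N$, we may assume that the right-hand side is at most $1/10$, and then \eqref{eq:linear} follows by integration.

The point $y$ has type I. By Step~(1) of the proof of Proposition~\ref{prop:boxes}, the map $\Theta_0^{-1}$ is defined on $D(y,c\kappa)\subseteq\Sigma$. Since $\Sigma$ is uniformly transverse to $\F$, we have $c/\kappa\leq|h_0'(y)|\leq C/\kappa$. Thus $\rho(y)\leq C\eta\kappa$. Cauchy's estimates give the case $d=0$ and the last assertion of the lemma.

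Suppose that the claim holds for $i$, and let $j$ be adjacent to $i$. Then $|h_i|\leq2|h_i'(y)|\rho(y)\leq2\eta$. If $\Theta_i$ fits into $\Theta_j$, we extend $h_j$ as $B\circ h_i$. If $\Theta_j$ fits into $\Theta_i$, then $h_i=B\circ h_j$ as germs, and
\[
|h_i|\leq2|B'(0)|\,|h_j'(y)|\,\rho(y)\leq2|B'(0)|\eta .
\]
By Lemma~\ref{lem:transition} and Koebe's theorems, $B^{-1}\circ h_i$ is then defined on $D(y,\rho(y))$ and bounded by $8\eta$, and it extends $h_j$. In either case $B$ is evaluated only on $D(0,8\eta)$, where $|\log(B'/B'(0))|\leq K\eta$. The chain rule completes the induction. The identities for all other adjacent pairs persist by analytic continuation.
\end{proof}

Now fix $y'\in D(y,\rho(y))$, and define injective holomorphic maps into leaves by
\[
f_i\colon Q_i\to M\setminus E,\qquad f_i(\xi)=\Theta_i\big(G_i^{-1}(\xi),h_i(y')\big).
\]

\begin{Lemma}\label{lem:glue}
The maps $f_i$ have lifts $\psi_i\colon Q_i\to\D$ under $\phi_{y'}$, and there is a holomorphic map $\Psi\colon\Omega\to\D$ with $\Psi(0)=0$, such that
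\[
|\Psi-\psi_i|\leq K\eta\quad\text{on }P_i\cap\Omega .
\]
Moreover, $\psi_0(\xi_*)=0$ for a point $\xi_*=O(\eta r_0)$.
\end{Lemma}

\begin{proof}
\emph{Step (1).} Let $\xi\in P_i\cap P_j$. We claim that there is a holomorphic function $\alpha$ on $D(\xi,r_i/K)$ such that
\begin{equation}\label{eq:alpha}
f_i=f_j\circ\alpha,\qquad |\alpha-\mathrm{id}|\leq K\eta\,r_i .
\end{equation}
If $\Theta_i$ fits into $\Theta_j$, take $\alpha=G_j\circ A(G_i^{-1}(\cdot),h_i(y'))$. Then \eqref{eq:alpha} follows from Lemmas~\ref{lem:transition} and~\ref{lem:holonomy} and Koebe's theorems. In the other case, invert the corresponding map on a disc of half the radius, using Rouch\'e's theorem.

By Lemma~\ref{lem:holonomy}, we have $f_0(\xi_*)=y'$ for some $\xi_*=O(\eta r_0)$. Since the adjacency graph is connected, all the $f_i$ take values in the leaf through $y'$.

\smallskip
\noindent\emph{Step (2).} Say that lifts $\psi_i$ of $f_i$ and $\psi_j$ of $f_j$ \emph{match} at $\xi\in P_i\cap P_j$ if $\psi_i(\xi)\in\psi_j(Q_j)$. Because $f_j$ is injective, this is equivalent to $\psi_i=\psi_j\circ\alpha$ on the domain of $\alpha$. So each $\psi_i$ matches exactly one $\psi_j$, which is locally constant in $\xi$.

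Matching at $\xi$ is an equivalence relation. It is symmetric because $\alpha$ takes the value $\xi$. It is transitive because, by \eqref{eq:alpha}, the point $\alpha(\xi)$ lies in the domain of any other such map attached to $\xi$. The sets of lifts thus glue to a covering space of $\Omega$. Since $\Omega$ is simply connected, and each $P_i\cap\Omega$ is nonempty and convex, we can choose lifts $\psi_i$ which match throughout $\Omega$ and satisfy $\psi_0(\xi_*)=0$. As $|\psi_j|\leq1$ on $Q_j$, Cauchy's estimate and \eqref{eq:alpha} give
\[
|\psi_i-\psi_j|\leq K\eta\quad\text{on }P_i\cap P_j\cap\Omega .
\]

\smallskip
\noindent\emph{Step (3).} Choose smooth functions $0\leq\widetilde\chi_i\leq1$, supported in $P_i$ and equal to $1$ on $D(\xi_i,r_i/16)$, with gradients bounded by $C/r_i$. The functions $\chi_i=\widetilde\chi_i\prod_{j<i}(1-\widetilde\chi_j)$ form a partition of unity on $\Omega$. Put $\Psi_0=\sum_i\chi_i\psi_i$. On $P_j\cap\Omega$ we have $\dbar\Psi_0=\sum_i(\psi_i-\psi_j)\dbar\chi_i$, and therefore
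\[
|\dbar\Psi_0|\leq K\eta\sum_i r_i^{-1}\mathbf 1_{P_i}.
\]
The convolution of $r_i^{-1}\mathbf 1_{P_i}$ with $1/|\xi|$ is bounded by an absolute constant. Subtracting from $\Psi_0$ the Cauchy transform of $\mathbf 1_\Omega\,\dbar\Psi_0$, we obtain a holomorphic function $\Psi_1$ on $\Omega$ with $|\Psi_1-\psi_i|\leq K\eta$ on each $P_i\cap\Omega$. In particular $|\Psi_1|\leq1+K\eta$ and $|\Psi_1(0)|\leq K\eta$. Take $\Psi=(\Psi_1-\Psi_1(0))/(1+3K\eta)$.
\end{proof}

\begin{Prop}\label{prop:shadow}
There is a moderate $K_4$ such that the following hold for $y\in\Sigma_0$ and $y'\in D(y,\rho(y))$.
\begin{enumerate}
\item For every $i$ and every $|a|\leq1/2$, the point $\Theta_i(a,h_i(y'))$ lies on the leaf through $y'$, within Poincar\'e distance $\log K_4$ of $y'$.
\item If $\|\phi_{y'}'(0)\|_\omega\leq\|\phi_y'(0)\|_\omega$, then $\dist_R(y,y')\leq C/T$.
\end{enumerate}
\end{Prop}

\begin{proof}
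(1) Choose $\xi\in P_i$ with $|\xi|\leq s$. The Schwarz lemma gives $|\Psi(\xi)|\leq s/s'\leq1-1/K$. By Lemma~\ref{lem:glue}, we have $|\psi_i(\xi)|\leq1-1/(2K)$. Hence $f_i(\xi)$ is within distance $\log(4K)$ of $y'$. By the Schwarz lemma again, any two points $\Theta_i(a,h_i(y'))$ with $|a|\leq1/2$ are within distance $2\log3$ of one another, and $f_i(\xi)$ is one of them.

(2) The box $\Theta_0$ has type I, and $y'$ has box coordinates $O(\eta)$. Cauchy's estimates and Koebe's theorems give
\[
\|\phi_{y'}'(0)\|_\omega\,|\psi_0'(\xi_*)|
=\|f_0'(\xi_*)\|_\omega=(1+O(\eta))\,\|\phi_y'(0)\|_\omega .
\]
Thus $|\psi_0'(\xi_*)|\geq1-C\eta$. Brody hyperbolicity gives $r_0\geq c\kappa\geq1/K$. By Lemma~\ref{lem:glue} and Cauchy's estimates, it follows that $|\Psi'(0)|\geq1-K\eta\geq1-T^{-3}$.

Let $\theta=\arg\Psi'(0)$ and $F(\xi)=s'e^{-i\theta}\Psi(\xi)/\xi$. Then $|F|\leq1$ on $\Omega$, and $F(0)$ is real and at least $1-CT^{-3}$. Since $\re(1-F)\geq0$, for $\xi\in\D_R$ we have
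\[
|1-F(\xi)|\leq(1-F(0))\,\frac{s'+|\xi|}{s'-|\xi|}\leq CT^{-2}.
\]
Consequently $|\psi_i(\xi)-e^{i\theta}\xi|\leq CT^{-2}$ for $\xi\in P_i\cap\D_R$, and these two points are within hyperbolic distance $C/T$. Brody hyperbolicity yields
\[
\dist\big(f_i(\xi),\phi_{y'}(e^{i\theta}\xi)\big)\leq C/T .
\]
Finally, (Li) gives $\dist(\phi_y(\xi),f_i(\xi))\leq C|h_i(y')|\leq C\eta$.
\end{proof}

\section{Finiteness of the hyperbolic entropy}\label{sec:entropy}

The exponent $n$, and with it $\eta$, is now fixed. We first count on a transversal.

\begin{Prop}\label{prop:transversal}
The set $\Sigma_0$ can be partitioned into moderately many sets, each of $\dist_R$-diameter at most $C/T$.
\end{Prop}

\begin{proof}
Let $\mathcal P$ be given by (Ma). Let $Z$ be the set of points of $\Sigma$ which are within leafwise Poincar\'e distance $\log K_4$ of a point of $\mathcal P$. We claim that $|Z|$ is moderate.

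For any $x\in M\setminus E$, the set $\phi_x^{-1}(\Sigma)$ is $c$-separated in the hyperbolic metric. Indeed, by Brody hyperbolicity, the disc of radius $c$ about one of its points maps into a single plaque of the chart in Notation~\ref{notation}. It does so injectively, because the plaque is simply connected, and the plaque meets $\Sigma$ only once. Hence each $x\in\mathcal P$ contributes at most $CK_4$ points to $Z$, which proves the claim.

Given $y\in\Sigma_0$, choose an index $i$ attaining the maximum in \eqref{eq:rho}, so that $|h_i'(y)|\rho(y)=\eta$. Take $b_1$ and $b_2$ as in (Ma) for the box $\Theta_i$. By \eqref{eq:linear} and Rouch\'e's theorem, there are $y_1,y_2\in D(y,\rho(y))$ with $h_i(y_1)=b_1$ and $h_i(y_2)=b_2$. Proposition~\ref{prop:shadow}(1) shows that $y_1,y_2\in Z$. By \eqref{eq:linear},
\[
\tfrac9{10}|b_j|\leq|h_i'(y)|\,|y_j-y|\leq\tfrac98|b_j|\qquad(j=1,2).
\]
Therefore $|y_1-y|\leq\frac5{16}|y_2-y|$ and $|y_2-y|\leq\frac9{16}\rho(y)$, which gives
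\begin{equation}\label{eq:pair}
2|y-y_1|\leq|y_1-y_2|<\rho(y).
\end{equation}

Partition $\Sigma_0$ according to the pair $(y_1,y_2)\in Z^2$. If $y$ and $y'$ have the same pair, then \eqref{eq:pair} yields
\[
|y-y'|\leq|y_1-y_2|<\min\{\rho(y),\rho(y')\}.
\]
After interchanging them if necessary, we have $\|\phi_{y'}'(0)\|_\omega\leq\|\phi_y'(0)\|_\omega$. Proposition~\ref{prop:shadow}(2) now gives $\dist_R(y,y')\leq C/T$.
\end{proof}

\begin{Thm}\label{thm:main}
There is an absolute constant $h_0$ such that every Brody hyperbolic holomorphic foliation $\F$ on a compact complex surface, with arbitrary singularities, satisfies $h(\F)\leq h_0$.
\end{Thm}

\begin{proof}
Fix $\eps>0$, smaller than the distance between any two points of $E$. Let $M_\eps$ be the compact set of points at distance at least $\eps/4$ from $E$. There are finitely many transversals $\Sigma_0$, as in Notation~\ref{notation}, such that each point of $M_\eps$ is within leafwise Poincar\'e distance $1$ of one of them. Apply Proposition~\ref{prop:transversal} to each, with $2R+1$ in place of $R$, and pick a representative in each piece. We obtain a set $\mathcal Y$ of moderate cardinality.

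Let $\mathcal A$ be the set of automorphisms $\gamma$ of $\D$ with $\gamma(0)\in\overline\D_{R+1}$. These have the form $\gamma(\xi)=e^{i\theta}(\xi+a)/(1+\overline a\xi)$ and send $\D_R$ into $\D_{2R+1}$. Their values on $\D_R$ depend on $(a,\theta)$ with a moderate Lipschitz constant, measured in the hyperbolic metric. So there is a subset $\mathcal A_0$ of moderate cardinality such that each element of $\mathcal A$ is within hyperbolic distance $e^{-R}$ of an element of $\mathcal A_0$, uniformly on $\D_R$.

Let $x\in M\setminus E$. If $\phi_x(\D_R)$ misses $M_\eps$, then on $\D_R$ the map $\phi_x$ is within $\eps/4$ of a constant map with value in $E$. Otherwise $\phi_x=\phi_y\circ\gamma$, for some $y$ on one of the transversals and some $\gamma\in\mathcal A$. We replace $y$ by its representative, absorb the resulting rotation into $\gamma$, and approximate by an element of $\mathcal A_0$. For large $R$, this shows that $\phi_x$ is within $\eps/4$ on $\D_R$ of a map $\phi_{y_0}\circ\gamma_0$, with $y_0\in\mathcal Y$ and $\gamma_0\in\mathcal A_0$.

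Two points assigned to the same map are within $\dist_R$-distance $\eps/2$. Hence, for all sufficiently large $R$,
\[
N(R,\eps)\leq|E|+|\mathcal Y|\,|\mathcal A_0|\leq e^{h_0R},
\]
with $h_0$ absolute. Only the threshold for $R$ depends on $\F$ and $\eps$, and the theorem follows.
\end{proof}

\begin{Cor}\label{cor:iff}
Let $\F$ be a holomorphic foliation on a compact complex surface, all of whose leaves are hyperbolic. Then $h(\F)<\infty$ if and only if $\F$ is Brody hyperbolic, and in that case $h(\F)\leq h_0$.
\end{Cor}

\begin{proof}
One direction is Theorem~\ref{thm:main}. Conversely, suppose that $h(\F)<\infty$. For every $\eps>0$, the number $N(R,\eps)$ is finite for large $R$. So on $\overline\D_1$ every $\phi_x$ is, up to rotation, within $\eps$ of one of finitely many continuous maps. The family $\{\phi_x\}$ is therefore equicontinuous at $0$, and Cauchy's estimate bounds $\|\phi_x'(0)\|$ uniformly. Every holomorphic disc in a leaf factors through some $\phi_x$, and the Schwarz lemma completes the proof.
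\end{proof}

\begin{Cor}\label{cor:entire}
Let $\F$ be a holomorphic foliation on a compact complex surface $M$. If no non-constant holomorphic map $\C\to M$ is tangent to $\F$ outside $E$, then $h(\F)\leq h_0$. In particular, this holds for every foliation on $M$ when $M$ is Kobayashi hyperbolic.
\end{Cor}

\begin{proof}
Suppose that $\F$ is not Brody hyperbolic. Brody's reparametrization lemma (\cite{Brody}) produces a non-constant map $\C\to M$ which is a locally uniform limit of holomorphic maps from discs into leaves. The limit annihilates the local holomorphic $1$-forms defining $\F$, contrary to the assumption. Thus Theorem~\ref{thm:main} applies.
\end{proof}

\begin{Rmk}
Degenerate singularities are plentiful in the setting of Corollary~\ref{cor:entire}. Let $M$ be a product of two curves of genus at least $2$. For a sufficiently ample line bundle $\mathcal L$, the sections of $TM\otimes\mathcal L$ realize any prescribed finite jet at a given point. After dividing out divisorial zeros, one obtains Brody hyperbolic foliations with saddle-nodes, or with singularities of arbitrarily high multiplicity.
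\end{Rmk}

\end{document}
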